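\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Fourier frames in fractal $L^2$-spaces with non-integral scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier bases of Jorgensen and Pedersen for self-affine measures rest on a Hadamard condition for the digits and an integrality condition for the scale. We remove the integrality condition, with frames in place of bases. For every digit set in $\RR^\nu$, and all but countably many real scales in the separated range, a Fourier frame exists if and only if the digits satisfy a spanning condition. Under the Hadamard condition, a weighted Parseval identity then holds up to an arbitrarily small error. For two digits on the line, there is a Fourier frame at every real scale $|R|\ge2$ which is not an algebraic integer of odd norm. We find new obstructions among the remaining scales, and we decide all scales of degree at most two.
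\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: Frames for Fractal Measures}

Write $e_\xi(x)=e^{i2\pi\xi\cdot x}$ for $x,\xi\in\RR^\nu$, and let $\mu$ be a probability measure of compact support. A countable set $\Lambda\subset\RR^\nu$ gives a \emph{Fourier frame} for $\mu$ if, for some $0<\alpha\le\beta<\infty$,
\begin{equation}\label{frame}
\alpha\|f\|^2\le\sum_{\lambda\in\Lambda}|\ip{f}{e_\lambda}|^2\le\beta\|f\|^2,\qquad f\in L^2(\mu).
\end{equation}
Every $f$ then has a stable expansion in the exponentials $e_\lambda$. The case $\alpha=\beta=1$ is that of an orthonormal basis.

Jorgensen and Pedersen \cite{JP} found such bases for singular measures built from an expansive matrix $R$ and a finite digit set $B$. They assume that $B$ has a \emph{Hadamard partner}, that is, a set $L\ni0$ with $\#L=\#B=N$ for which $N^{-1/2}(e^{i2\pi b\cdot l})$ is unitary. They also assume that $R^nb\cdot l\in\ZZ$ for all $n\ge1$, $b\in B$, $l\in L$. With a nondegeneracy condition on $L$, they obtain a basis at the scale $rR$ for every large integer $r$. For two digits on the line they prove that even scales have a basis and odd scales do not. \L aba and Wang \cite{LaWa} on the line, and Dutkay, Haussermann and Lai \cite{DHL} in all dimensions, showed that every integral Hadamard triple gives a basis. An and Lai \cite{AL} treated digit sets of product form. For bases, integrality cannot be dropped: by Dai's theorem \cite{Dai}, the two-digit measure has a basis only at even integer scales.

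Strichartz \cite{Str} asked whether a frame survives at scale three. Lai and Wang \cite{LW} built Moran measures with frames but no orthonormal basis of exponentials; their construction changes the scale from one level to the next. For self-similar measures, the recent results have been negative. De Dios Pont, Liehr and Taylor \cite{DLT} excluded odd integer scales. Independently, Fu, Song and Wang \cite{FSW} excluded separated scales having an odd integer power, and Fu and Wang \cite{FW} extended this to consecutive digits. Overlapping scales were excluded in \cite{WT,W}.

We show that, in the separated range, failure is the exception. For a Hadamard pair $B,L$ and any invertible $R_0$, the scale $rR_0$ has a frame for all large \emph{real} $r$ outside a countable set, with no integrality assumed. For these $r$ we determine exactly which digit sets have frames (Theorem \ref{main}). For two digits, every $|R|\ge2$ has a frame unless $R$ is an algebraic integer of odd norm (Theorem \ref{two}). To our knowledge these are the first singular self-similar measures with a Fourier frame and no orthonormal basis of exponentials. One might now expect roots of odd integers to be the only separated exceptions. This is false: quadratic units, and certain cubic units, also fail. We do not obtain a full classification of the algebraic integers of odd norm and degree at least three.

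Our tool is the cone of weak limits of finite sums of rank-one projections onto exponentials. At high frequencies, Fourier analysis on $\mu$ sees only those translations which change finitely many digits. The cone therefore contains tensor products which no finite set of real frequencies realizes, and a convexity argument assembles these into a frame. We begin with an example.

\section{An Example: Scale Five Halves}

Keep the first and the last two fifths of an interval, and iterate. The uniform measure on the resulting Cantor set is, up to an affine map, the law of $\sum_{i\ge1}(5/2)^{-i}\omega_i$, with independent uniform $\omega_i\in\{0,1\}$. It has no orthonormal basis of exponentials \cite{Dai}. We produce a frame for it in Section \ref{revisit}.

In general, let $R$ be a real $\nu$-by-$\nu$ matrix whose eigenvalues have modulus greater than one. Let $B\subset\RR^\nu$ be finite, with $0\in B$ and $N=\#B\ge2$. Let $\mu$ be the image of the uniform product measure on $B^{\mathbb N}$ under
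\[
\pi(\omega)=\sum_{i\ge1}R^{-i}\omega_i,
\]
and let $K$ be its support. (In \cite{JP} the sum starts at $i=0$, which is a linear change of variables.) We use $\pi$ for finite words as well.

Unless stated otherwise, $(R,B)$ is \emph{separated}, meaning that $\pi$ is injective. This holds for $R=rR_0$ when $R_0$ is invertible and $|r|$ is large, and for $B=\{0,1\}$ when $|R|>2$. The \emph{cylinders of level $n$} are the sets $K_u=\pi(u)+R^{-n}K$, $u\in B^n$. The sets $b+K$, $b\in B$, are disjoint and compact, and $\sup_m\|R^{-m}\|<\infty$. Hence there is $\delta>0$ such that, for every $n$,
\begin{equation}\label{sep}
|R^n(x-x')|\ge\delta\quad\text{if $x,x'$ lie in different cylinders of level $n$.}
\end{equation}

We identify $L^2(\mu)$ with the infinite tensor product of copies of $L^2(B)$. Let $H_n$ be the space of functions of the first $n$ digits, and $P_n$ the projection onto it. On $L^2(B)$, let $p$ be the projection onto the constants and put $q=I-p$. A subscript $i$ on an operator of $L^2(B)$ means that it acts on the $i$th digit. Inner products are linear in the first variable.

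Let $\Gamma$ be the group generated by $B$. For a character $\chi$ of $\Gamma$, let $p_\chi$ be the projection of $L^2(B)$ onto $\chi|_B$. Put $\Gamma_k=\sum_{i=1}^kR^{-i}\Gamma$. A character $\chi$ of $\Gamma_k$ defines the unit vector $\chi^{(k)}(\omega)=\chi(\pi(\omega_1\dots\omega_k))$ in $H_k$. We shall use two conditions.
\begin{itemize}
\item[(Z)] The functions $\chi|_B$, where $\chi$ is a character of $\Gamma$ with $\sum_{b\in B}\chi(b)=0$, span the range of $q$.
\item[(I)] If a finite sum $\sum_{i\in\ZZ}R^{-i}\gamma_i$ is zero, where $\gamma_i\in B-B$ for $i<0$, $\gamma_0\in\Gamma$, and $\gamma_i\in(B-B)+(B-B)$ for $i>0$, then every $\gamma_i$ is zero.
\end{itemize}
Condition (Z) concerns the digits alone. It holds when $B$ has a Hadamard partner $L$, since then $q=\sum_{l\in L\setminus\{0\}}p_{e_l}$. It is strictly weaker: the cube roots and eighth roots of unity at which $(1+z+z^2)(1+z^4)$ vanishes verify (Z) for $B=\{0,1,2,4,5,6\}$, which has no Hadamard partner. It fails for $B=\{0,1,3\}$.

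\section{Frame Measures and Generic Scales}

Following \cite{DHW}, a positive measure $\rho$ on $\RR^\nu$ is a \emph{frame measure} with bounds $\alpha,\beta$ if \eqref{frame} holds with the sum replaced by $\int|\ip f{e_\xi}|^2\,d\rho(\xi)$. Testing on exponentials shows that $\rho$ is locally finite.

Freeman and Speegle \cite{FS} proved that if a bounded measurable family of vectors in a separable Hilbert space satisfies the frame inequalities with respect to a $\sigma$-finite measure, on a space whose points are measurable, then some sequence drawn from the family is a frame. In a frame of unit vectors, no vector is repeated more often than the upper bound, so repetitions may be deleted. Thus \emph{$\mu$ has a Fourier frame if and only if it has a frame measure}.

\begin{theorem}\label{main}
Let $(R,B)$ be separated.
\begin{enumerate}
\item If $\mu$ has a Fourier frame, then \textup{(Z)} holds.
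\item If \textup{(Z)} and \textup{(I)} hold, then $\mu$ has a Fourier frame.
\item Let $R=rR_0$, where $r\in\RR$ is transcendental over the countable field generated by the entries of $R_0$ and the coordinates of the points of $B$. Then $\mu$ has a Fourier frame if and only if \textup{(Z)} holds. If $B$ has a Hadamard partner, then for each $\varepsilon>0$ there are a countable set $\Lambda$ and weights $w_\lambda>0$ with
\begin{equation}\label{parseval}
(1-\varepsilon)\|f\|^2\le\sum_{\lambda\in\Lambda}w_\lambda|\ip f{e_\lambda}|^2\le(1+\varepsilon)\|f\|^2,\qquad f\in L^2(\mu).
\end{equation}
\end{enumerate}
\end{theorem}

Write $\mu_R$ for the measure with $\nu=1$, $B=\{0,1\}$ and real scale $R$. Reversing the digits in odd places shows that $\mu_{-R}$ is a translate of $\mu_R$.

\begin{theorem}\label{two}
Let $|R|>1$.
\begin{enumerate}
\item[(a)] If $|R|\ge2$ and $R$ is not an algebraic integer of odd norm, then $\mu_R$ has a Fourier frame.
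\item[(b)] There is no Fourier frame for $\mu_R$ in each of these cases:
\begin{enumerate}
\item[(i)] $|R|<2$;
\item[(ii)] some power of $R$ is an odd integer;
\item[(iii)] some power of $R$ is a quadratic unit;
\item[(iv)] $R$ is a cubic unit with non-real conjugates, and $2<|R|<2\sqrt2$.
\end{enumerate}
\item[(c)] If $R$ has degree at most two over $\mathbb Q$, then $\mu_R$ has a Fourier frame unless \textup{(i)}, \textup{(ii)} or \textup{(iii)} holds.
\end{enumerate}
\end{theorem}

Here powers have positive integer exponents. Case (i) is the theorem of \cite{WT,W} that a uniform self-similar measure on the line, with $N$ maps of common ratio greater than $1/N$, has no frame measure. We quote it. Case (ii) is due to \cite{DLT,FSW}. Since $\mu_{\pm2}$ is Lebesgue measure on an interval, only $|R|>2$ will concern us.

\section{Limits of Frame Operators: Translations}

For a finite positive measure $\tau$ on $\RR^\nu$, let
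\[
S_\tau f=\int\ip f{e_\xi}e_\xi\,d\tau(\xi).
\]
This operator on $L^2(\mu)$ is positive and compact. Let $\cC$ be the convex cone of all weak operator limits of sequences $S_{\tau_k}$. The convexity device in the next lemma is familiar from quasicentral approximate units \cite{Arv}.

\begin{lemma}\label{mazur}
Each $A\in\cC$ is the strong limit of a sequence $S_{\tau_m}$ with $\tau_m$ finitely supported and $\|S_{\tau_m}\|\le\|A\|$. Consequently, $\cC$ is closed under weak limits of sequences.
\end{lemma}

\begin{proof}
Assume $A\ne0$, and let $S_{\tau'_k}\to A$ weakly. The compact operators $S_{\tau'_k}-P_kAP_k$ are uniformly bounded and tend to zero in the weak operator topology. The dual of the space of compact operators is the trace class, so they tend to zero weakly in that Banach space. By Mazur's theorem, some convex combination of the terms with $k\ge m$ has norm less than $1/m$. The same combination $A_m$ of the operators $P_kAP_k$ has norm at most $\|A\|$, and $A_m\to A$ strongly.

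We thus have a measure $\tau$ with $\|S_\tau-A_m\|<1/m$. Since $\xi\mapsto e_\xi$ is norm continuous, $\tau$ may be taken finitely supported. Multiply it by $\|A\|/(\|A\|+1/m)$. The last assertion follows because the weak operator topology is metrizable on bounded sets.
\end{proof}

For $z\in\RR^\nu$, let $E_{z,k}$ be the union of those cylinders $K_u$ of level $k$ for which $K_u-z$ is again a cylinder of level $k$. These sets increase to a set $E_z$. It consists of the $x\in K$ such that $x-z\in K$ and the digits of $x$ and $x-z$ eventually agree. Define a partial isometry $U_z$ by
\[
\ip{U_zf}g=\int_{E_z}f(x)\overline{g(x-z)}\,d\mu(x).
\]
For a trigonometric polynomial $\varphi=\sum c_ze_z$, put $A_\varphi=\sum c_zU_z$.

The following lemma is close to results of Elekes, Keleti and M\'ath\'e \cite{EKM} on intersections of copies of a self-similar set.

\begin{lemma}\label{coin}
For every $z$, the set $E=(K\cap(K+z))\setminus E_z$ is $\mu$-null.
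\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{small}
\sup_{s\ne0}\mu(K\cap(K-s))<1.
\end{equation}
Suppose $|s|\ge\delta/\|R\|$, and let $x_0$ maximize $x\cdot s$ on $K$. If $|x-x_0|<\delta/\|R\|$, then $(x+s)\cdot s>x_0\cdot s$, so $x+s\notin K$. This ball contains a cylinder whose level does not depend on $s$. For smaller $s\ne0$, let $j$ be the largest integer with $|R^js|<\delta$. Then $|R^js|\ge\delta/\|R\|$. By \eqref{sep}, points $x$ and $x+s$ of $K$ lie in the same cylinder of level $j$. Hence $\mu(K\cap(K-s))=\mu(K\cap(K-R^js))$, and \eqref{small} follows.

Suppose now that $\mu(E)>0$. By \eqref{sep}, a translate of a cylinder meets a bounded number of cylinders of the same level. So translation by $-z$ changes the measure of compact subsets of $K\cap(K+z)$ by a bounded factor, and it preserves null sets in both directions. By martingale convergence, there is $x\in E$ such that $x$ is a density point of $E$ and $y=x-z$ is a density point of $E-z$, with respect to cylinders.

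Write
\[
R^n(K-x)=K+D_n,\qquad R^n(K-y)=K+D_n'.
\]
In each set, the translates of $K$ are the images of the cylinders of level $n$, and they are at mutual distance at least $\delta$. Call the images of the cylinders of level $n+l$ the \emph{$l$-pieces}. Both sets contain $F_n=R^n(E-x)$. By \eqref{sep}, their points in a fixed ball come from the cylinders of level $n-m$ containing $x$ and $y$, with $m$ fixed. Therefore, for fixed $l$, the proportion of each $l$-piece in that ball which is occupied by $F_n$ tends to one, uniformly.

Pass to a subsequence along which $D_n\to D$ and $D_n'\to D'$ on bounded sets. Since $l$ above is arbitrary, $K+D=K+D'$. Fix $d\in D$, and $l$ with $\operatorname{diam}R^{-l}K<\delta$. Each $l$-piece of $K+D'$ either lies in $K+d$ or misses it. Hence
\[
K+d=R^{-l}K+G=R^{-l}K+G',
\]
where the finite sets $G$ and $G'$ list the positions of $l$-pieces in the two decompositions. Comparing support functions, we see that $G$ and $G'$ have the same convex hull. So they share a vertex.

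For large $n$ in the subsequence, we thus have cylinders $K_u,K_v$ of level $n+l$ with $K_u-z=K_v+R^{-n-l}s_n$, where $s_n\to0$, and the proportion of $E$ in $K_u$ tends to one. Once $|s_n|<\delta$, the set $K_u-z$ meets $K$ only inside $K_v$. So $\mu(K\cap(K-s_n))\to1$, and \eqref{small} forces $s_n=0$ for large $n$. Then $K_u\subset E_z$, a contradiction.
\end{proof}

Fix a probability density $h$ on $\RR^\nu$ whose Fourier transform $\kappa$ is nonnegative and supported in $\{|u|<\delta/2\}$. Let $\sigma_k$ be the image of $N^kh(t)\,dt$ under $R^{*k}$, and put
\[
c=\iint\kappa(x-y)\,d\mu(x)\,d\mu(y)\in(0,1].
\]

\begin{proposition}\label{limit}
If $\varphi\ge0$ is a trigonometric polynomial, then $S_{\varphi\sigma_k}\to cA_\varphi$ weakly. In particular $A_\varphi\in\cC$, and $I\in\cC$.
\end{proposition}

\begin{proof}
We have $\ip{S_{\varphi\sigma_k}f}g=\sum_zc_zt_{k,z}(f,g)$, where
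\[
t_{k,z}(f,g)=N^k\iint f(x)\overline{g(y)}\,\kappa\bigl(R^k(x-y-z)\bigr)\,d\mu(x)\,d\mu(y).
\]
For fixed $x$, the $y$-integration takes place in a single cylinder of level $k$, by \eqref{sep}. The same holds with $x$ and $y$ exchanged. By Schur's test, these forms have norm at most one. So we may assume $f,g\in H_n$ and $k\ge n$.

If $x\in K_u\subset E_{z,k}$, the relevant cylinder is $K_u-z$. After rescaling, the points $x\in E_{z,k}$ contribute exactly
\[
c\int_{E_{z,k}}f(x)\overline{g(x-z)}\,d\mu(x),
\]
which tends to $c\ip{U_zf}g$. The other points contribute at most
\[
\|f\|_\infty\|g\|_\infty\,\mu\{x\notin E_{z,k}:\operatorname{dist}(x-z,K)\le\delta\|R^{-k}\|\}.
\]
This tends to zero by Lemma \ref{coin}.
\end{proof}

\section{Proof of Theorem \ref{main}: Frames at Infinity}

Whether a frame exists is decided modulo compact operators.

\begin{theorem}\label{crit}
Let $0<\alpha\le\beta$. Suppose that $A_n\in\cC$, that $A_n\to0$ strongly, and that
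\[
\alpha I-C_n\le A_n\le\beta I
\]
with $C_n$ compact. Then for each $\varepsilon\in(0,\alpha)$ there is a purely atomic frame measure with bounds $\alpha-\varepsilon$ and $\beta+\varepsilon$. Conversely, a frame measure with bounds $\alpha,\beta$ yields such a sequence $A_n$.
\end{theorem}

\begin{proof}
For the converse, take for $A_n$ the frame operator of the restriction of the measure to $\{|\xi|>n\}$.

For the direct statement, fix an integer $M\ge1$ and numbers $\varepsilon_j>0$, $j\ge-M$, with sum $\eta<\alpha/2$. Put $Q_j=0$ and $A^j=\alpha I$ for $j\le0$. For $j\ge1$ we choose $Q_j=P_{n_j}$, with $n_j$ strictly increasing, and a term $A^j$ of the given sequence. For $j\ge-M$ we choose a finitely supported measure $\tau_j$, and write $S_j=S_{\tau_j}$. We require
\begin{gather*}
\|A^jQ_j\|\le\varepsilon_j,\qquad \ip{A^jg}g\ge(\alpha-\varepsilon_j)\|g\|^2\quad\text{if }Q_{j+1}g=0,\\
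\|S_j\|\le\beta,\qquad\|(S_j-A^j)Q_{j+M+1}\|\le\varepsilon_j,\qquad\|S_j(I-Q_{j+M+2})\|\le\varepsilon_j.
\end{gather*}
Start with $n_1=1$. Once $Q_j$ is known, choose $A^j$ by strong convergence and $\tau_{j-M-1}$ by Lemma \ref{mazur}. The two remaining conditions on $A^j$ and $S_{j-M-1}$ involve $Q_{j+1}$. By compactness they hold when $n_{j+1}$ is large.

Put $\Delta_i=Q_{i+1}-Q_i$ and $W_j=\Delta_{j+1}+\dots+\Delta_{j+M}$. Then $\sum_{j\ge-M}W_j=MI$, and
\[
(\alpha-2\eta)\|W_jf\|^2\le\|S_j^{1/2}W_jf\|^2\le\beta\|W_jf\|^2.
\]
Since $I-W_j=Q_j+\Delta_j+\Delta_{j+M+1}+(I-Q_{j+M+2})$, we also have
\[
\|S_j^{1/2}(I-W_j)f\|\le\sqrt\beta\,\|(\Delta_j+\Delta_{j+M+1})f\|+3\sqrt{\varepsilon_j}\,\|f\|.
\]
By Minkowski's inequality in $j$, for $\|f\|=1$ the number $(\sum_j\ip{S_jf}f)^{1/2}$ lies between
\[
\sqrt{M(\alpha-2\eta)}-\sqrt{2\beta}-3\sqrt\eta\qquad\text{and}\qquad\sqrt{M\beta}+\sqrt{2\beta}+3\sqrt\eta.
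\]
Take $\rho=M^{-1}\sum_j\tau_j$, with $M$ large and $\eta$ small.
\end{proof}

Our negative results come from the next lemma. The idea of moving test functions to distant digits, and comparing them with the constant function, is that of \cite{DLT,FSW,FW}.

\begin{lemma}\label{obst}
Let $\rho$ be a frame measure with bounds $\alpha,\beta$. Let $f,g_1,\dots,g_s\in H_k$, with $\int f\,d\mu=0$. Suppose that
\[
|\ip f{\chi^{(k)}}|^2\le\sum_i|\ip{g_i}{\chi^{(k)}}|^2
\]
for every character $\chi$ of $\Gamma_k$ with $\ip1{\chi^{(k)}}=0$. Then $\alpha\|f\|^2\le\beta\sum_i\|g_i\|^2$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$, and let $(v_l)$ be an orthonormal basis of $H_k$, so that $\sum_l|\ip{v_l}{\chi^{(k)}}|^2=1$. The character group is compact. Hence there is $C$ such that, for all $\chi$,
\[
|\ip f{\chi^{(k)}}|^2\le\sum_i|\ip{g_i}{\chi^{(k)}}|^2+\varepsilon\sum_l|\ip{v_l}{\chi^{(k)}}|^2+C|\ip1{\chi^{(k)}}|^2.
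\]
For $g\in H_k$, let $g^{[n]}$ be $g$ applied to the digits $n+1,\dots,n+k$. Then $\ip{g^{[n]}}{e_\xi}=w\ip g{\chi^{(k)}}$, where $\chi$ is the restriction of $e_{R^{*-n}\xi}$ to $\Gamma_k$, and $w$ does not depend on $g$ and has $|w|\le1$. Multiply the inequality by $|w|^2$ and integrate over $|\xi|>T$:
\[
\int_{|\xi|>T}|\ip{f^{[n]}}{e_\xi}|^2d\rho\le\beta\sum_i\|g_i\|^2+\varepsilon\beta N^k+C\int_{|\xi|>T}|\ip1{e_\xi}|^2d\rho.
\]
On $|\xi|\le T$, the functions $\ip{f^{[n]}}{e_\xi}$ tend uniformly to zero, because $f$ has mean zero. Apply the lower frame bound to $f^{[n]}$. Let $n\to\infty$, then $T\to\infty$, then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) If (Z) fails, some nonzero $f\in H_1$ is orthogonal to $1$ and to every $\chi^{(1)}$ of mean zero. Apply Lemma \ref{obst} with $g_1=0$.

(2) For a trigonometric polynomial $\psi=\sum_{\gamma\in\Gamma}c_\gamma e_\gamma$, define an operator $m(\psi)$ on $L^2(B)$ by
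\[
\ip{m(\psi)f}g=N^{-1}\sum_{b,b'\in B}c_{b-b'}f(b)\overline{g(b')}.
\]
Let $\psi_0=1+t\sum e_\gamma$, where the sum is over the nonzero $\gamma\in B-B$ and $1/t$ is their number. Then $\psi_0\ge0$. Also $m(\psi_0)=(1-t)I+tNp$, which is a positive multiple of $p+\theta q$ for some $\theta\in(0,1)$. For $\psi\ge0$ and $j\le k$, consider
\begin{equation}\label{phi}
\varphi(\xi)=\psi(R^{*-j}\xi)\prod_{j<i\le k}\psi_0(R^{*-i}\xi).
\end{equation}
Each term of its expansion has a frequency $z=\sum_iR^{-i}\gamma_i$, with $\gamma_j\in\Gamma$, $\gamma_i\in B-B$ for $j<i\le k$, and $\gamma_i=0$ otherwise. If $x\in E_z$, and $x$, $x-z$ have digits $\omega,\omega'$, then
\begin{equation}\label{rel}
\sum_iR^{-i}(\omega_i-\omega_i'-\gamma_i)=0.
\end{equation}
By (I), this finite relation holds exactly when $\omega_i-\omega_i'=\gamma_i$ for all $i$. Hence
\[
A_\varphi=m(\psi)_j\prod_{j<i\le k}m(\psi_0)_i.
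\]
Let $\psi$ run through the Fej\'er kernels centered at a point $\chi$ of the torus $\widehat\Gamma$. Then $c_\gamma\to\overline{\chi(\gamma)}$, so $m(\psi)\to Np_\chi$. Next let $k\to\infty$. Proposition \ref{limit} and Lemma \ref{mazur} give
\[
(p_\chi)_jM_j\in\cC,\qquad\text{where } M_j=\prod_{i>j}(p+\theta q)_i.
\]
We have $P_j\le M_j\le P_j+\theta(I-P_j)$ and $M_j-M_{j-1}=(1-\theta)q_jM_j$. Therefore
\begin{equation}\label{tele}
I-P_n\le\sum_{j>n}q_jM_j=\frac{I-M_n}{1-\theta}\le\frac{I-P_n}{1-\theta}.
\end{equation}
By (Z), some finite sum $Y$ of projections $p_\chi$ satisfies $\alpha_0q\le Y\le\beta_0q$, with $\alpha_0>0$. The operator $A_n=\sum_{j>n}Y_jM_j$ is in $\cC$, and it lies between $\alpha_0(I-P_n)$ and $\beta_0(1-\theta)^{-1}(I-P_n)$. Theorem \ref{crit} applies.

(3) By transcendence, a finite relation $\sum r^{-i}R_0^{-i}\gamma_i=0$ with arbitrary $\gamma_i\in\Gamma$ is trivial. So (I) holds. Moreover, $\psi_0$ may now be replaced by Fej\'er kernels centered at the trivial character, which gives $\theta=0$ in the limit. With a Hadamard partner we can take $Y=q$. Then $A_n=I-P_n$, and Theorem \ref{crit} applies with $\alpha=\beta=1$.
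\end{proof}

\section{The Example Revisited}\label{revisit}

From now on $\nu=1$, $B=\{0,1\}$ and $|R|>2$. Condition (Z) holds. In (I), the $\gamma_i$ are integers, with $|\gamma_i|\le1$ for $i<0$ and $|\gamma_i|\le2$ for $i>0$.

\begin{lemma}\label{nonint}
If $R$ is not an algebraic integer, then \textup{(I)} holds, and $\mu_R$ has a Fourier frame.
\end{lemma}

\begin{proof}
In a nontrivial relation, let $\gamma_i$ be the first nonzero coefficient. It is the leading coefficient of an integer polynomial vanishing at $R$, so $|\gamma_i|\ge2$. Hence $i\ge0$, and all later coefficients have modulus at most $2$. This gives $2\le2/(|R|-1)$, which is false.
\end{proof}

Here $\psi_0(\xi)=1+\cos2\pi\xi$, $\theta=1/3$ and $Y=q$. At scale $5/2$, and at every other scale covered by the lemma, there are therefore frame measures with bounds arbitrarily close to $1$ and $3/2$.

\begin{remark}\label{units}
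Condition (I) also holds for many algebraic integers. Suppose that $R$ and one of its conjugates both have modulus at least $5$, and that one modulus is at least three times the other. A relation as in (I) holds at both numbers. If $\gamma_i=0$ for all $i<0$, its first nonzero term dominates, so it is trivial. Otherwise let $\gamma_{-n}$ be the first nonzero coefficient. Geometric series give $0.65\le|\gamma_0|/|w|^n\le1.35$ at both numbers $w$, which is impossible. For example, the two large roots of $t(t-10)(t-100)-1$ are cubic units at which there is a frame.
\end{remark}

\section{One Dimension: Even and Odd Norms}

The next proposition completes the proof of Theorem \ref{two}(a).

\begin{proposition}
If $R$ is an algebraic integer of even norm, then $\mu_R$ satisfies \eqref{parseval} for each $\varepsilon>0$, with suitable $\Lambda$ and $w_\lambda$.
\end{proposition}

\begin{proof}
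\emph{Step 1: operators of finite level.} An integer polynomial vanishing at $R$ has even constant term. Thus
\begin{equation}\label{even}
\sum_{i\le k}\gamma_iR^{-i}=0,\quad\gamma_i\in\ZZ\quad\Longrightarrow\quad\gamma_k\text{ is even}.
\end{equation}
For a character $\chi$ of $\Gamma_k$, let $p^{(k)}_\chi$ be the projection onto $\chi^{(k)}$ in the first $k$ digits, tensored with the identity in the others. Let $\cT_k$ be the closed convex cone generated by these operators. Let $\varphi\ge0$ have its frequencies in $\Gamma_k$, and regard it as a function on the torus $\widehat{\Gamma_k}$. By \eqref{even}, the operators $U_z$ with $z\in\Gamma_k$ change only the first $k$ digits. Comparing matrix entries, we get
\[
A_\varphi=2^k\int p_\chi^{(k)}\varphi(\chi)\,d\chi.
\]
These operators are dense in $\cT_k$, so $\cT_k\subset\cC$.

Again by \eqref{even}, there is a character $\eta_i$ of $\Gamma_i$ which is trivial on $\Gamma_{i-1}$ and has $\eta_i(R^{-i})=-1$. Hence
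\begin{equation}\label{tree}
p_\chi^{(i-1)}-p_\chi^{(i)}=p_{\chi\eta_i}^{(i)}\in\cT_i.
\end{equation}
Characters extend to larger groups, so $I\in\cT_1\subset\cT_2\subset\cdots$.

\emph{Step 2: removing a compact part.} No conjugate of $R$ has modulus one, since otherwise the minimal polynomial would be reciprocal and the norm would be $\pm1$. Let $V$ be the product of the archimedean completions of $\mathbb Q(R)$ in which $|R|>1$, and let $\iota:\mathbb Q(R)\to V$ be the embedding. The system $(R,\{0,\iota(1)\})$ on $V$ is expansive and separated. Its $L^2$-space is the same tensor product as before, and its operator $U_{\iota(z)}$ is our $U_z$. A point $\xi\in V$ gives the character $\chi_\xi=e_\xi\circ\iota$. The projections $p^{(i)}_{\chi_\xi}$ decrease to the rank-one projection $p^{(\infty)}_{\chi_\xi}$ onto the exponential $e_\xi$ of the system on $V$.

Let $\varphi=\sum c_ze_z\ge0$ have its frequencies in $\Gamma_k$. For $u,v\in B^\ell$ and a frequency $z$, put $w=R^\ell(\pi(u)-\pi(v)-z)$. For large $\ell$ this is an algebraic integer. In each embedding where $R$ has modulus less than one, $w$ is then bounded by a constant depending only on $R$. A nonzero algebraic integer has norm at least one in modulus. So, as in Garsia's lemma \cite{Gar}, either $w=0$ or $|\iota(w)|\ge\delta_1$, where $\delta_1>0$ depends only on $R$.

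Apply Proposition \ref{limit} on $V$, with $\kappa$ also supported in $\{|u|<\delta_1\}$. Then $\kappa(\iota(w))$ is $1$ if $w=0$ and is $0$ otherwise. Comparing matrix entries gives, for large $\ell$,
\[
A_\varphi=\int p_{\chi_\xi}^{(\ell)}\varphi(\chi_\xi)\,d\sigma_\ell(\xi).
\]
The proposition says that the positive compact operators
\[
Z_\ell=\int p_{\chi_\xi}^{(\infty)}\varphi(\chi_\xi)\,d\sigma_\ell(\xi)
\]
converge weakly to $cA_\varphi$, with $c>0$ independent of $\varphi$. By \eqref{tree}, $A_\varphi-Z_\ell$ is a strongly convergent sum of elements of $\bigcup_i\cT_i$.

\emph{Step 3: iteration.} Let $\cA$ be the set of strongly convergent sums $A$ of elements of $\bigcup_i\cT_i$ for which $I-A$ is positive and compact. Then $I\in\cA\subset\cC$. Fix $n$, and let $a=\inf_{A\in\cA}\tr(P_nA)$.

Take $A\in\cA$, a partial sum $X\in\cT_k$ of its series, and $\varepsilon\in(0,1)$. Choose $\psi\ge0$, with frequencies in $\Gamma_k$, so that $A_\psi$ is very close to $X$. The matrix of $X-A_\psi$ is Hermitian, and its entries depend only on $\pi(u)-\pi(v)$. So it equals $A_g$ for a real trigonometric polynomial $g$ with frequencies in $\Gamma_k$ and $\sup|g|<\varepsilon$. Then $\varphi=(1-\varepsilon)(\psi+g)+\varepsilon$ is nonnegative, and $A_\varphi=(1-\varepsilon)X+\varepsilon I$. By Step 2,
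\[
(1-\varepsilon)A+\varepsilon I-Z_\ell=(1-\varepsilon)(A-X)+(A_\varphi-Z_\ell)\in\cA.
\]
Take the trace against $P_n$. Let $\ell\to\infty$, then $\varepsilon\to0$ and $X\to A$. We obtain $a\le(1-c)\tr(P_nA)$ for every $A\in\cA$, so $a=0$.

Choose $A_n\in\cA$ with $\tr(P_nA_n)<1/n$. Since $0\le A_n\le I$, this sequence tends strongly to zero. Theorem \ref{crit} applies with $\alpha=\beta=1$.
\end{proof}

We turn to the obstructions at odd norm. Put $r_i=(-1)^{\omega_i}$. For a character $\chi$ of $\Gamma_k$, put $z_i=\overline{\chi(R^{-i})}$. For $J\subset\{1,\dots,k\}$,
\begin{equation}\label{walsh}
\Bigl\langle\prod_{i\in J}r_i,\chi^{(k)}\Bigr\rangle=\prod_{i\in J}\frac{1-z_i}2\prod_{i\notin J}\frac{1+z_i}2.
\end{equation}
The characters in Lemma \ref{obst} are those with some $z_j=-1$. At such a character, $\ip f{\chi^{(k)}}=0$ whenever $f$ does not depend on the $j$th digit.

This recovers case (ii) of Theorem \ref{two}(b). If $R^m$ is an odd integer, then $z_{m+1}=-1$ implies $z_1=-1$. So Lemma \ref{obst} applies with $k=m+1$, $f=r_{m+1}$ and $g_1=0$.

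\section{Quadratic and Cubic Scales}

\begin{proof}[Proof of Theorem \textup{\ref{two}(b)(iii)}]
Let $R^m$ be a quadratic unit. Then $R^{2m}$ has norm one. If its trace is $t$, then $R^{6m}$ has the even trace $t^3-3t$. By the recurrence for traces, $R^n+R^{-n}$ is an even integer whenever $6m$ divides $n$. For such $n$,
\begin{equation}\label{mirror}
z_j=-1\quad\Longrightarrow\quad z_{j-n}z_{j+n}=1.
\end{equation}
Choose a set $J$ of $s$ positive multiples of $6m$, with no three-term progression and with $\max J<2\min J$. Put $k=2\max J$ and
\[
f=\prod_{i\in J}r_i,\qquad g_j=r_j\prod_{i\in J\setminus\{j\}}\frac{r_i-r_{2j-i}}2\quad(j\in J).
\]
The indices in $g_j$ are distinct, so $\|g_j\|^2=2^{1-s}$. Suppose $z_j=-1$. If $j\notin J$, then $\ip f{\chi^{(k)}}=0$. If $j\in J$, then $z_{2j-i}=\bar z_i$ for $i\in J$, by \eqref{mirror}. For $|z|=1$ we have $(1-z)(1+\bar z)=-(1+z)(1-\bar z)$. So \eqref{walsh} gives $\ip{g_j}{\chi^{(k)}}=\ip f{\chi^{(k)}}$. By Lemma \ref{obst}, any frame bounds satisfy $\alpha\le\beta s2^{1-s}$. This fails for large $s$.
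\end{proof}

The cubic obstruction comes from counting.

\begin{proof}[Proof of Theorem \textup{\ref{two}(b)(iv)}]
We may assume $R>0$. A non-real conjugate $R'$ has $|R'|=R^{-1/2}$. Constants $C$ below depend only on $R$. Put $k=7n$ and $W=\{n+1,\dots,5n\}$. For $j\in W$, let $J=\{j-n,\dots,j+2n\}$. For $u\in\{0,1\}^J$, put $v(u)=\sum_{i\in J}u_iR^{j-i}\in\ZZ[R]$. Call two words equivalent if their values differ by a rational integer.

\emph{There are at most $CR^{2n}$ classes.} Indeed, $v(u)$ and its conjugate $v(u)'$ have modulus at most $CR^n$. The map $v\mapsto v-v'$ identifies $\ZZ[R]/\ZZ$ with the lattice $(R-R')(\ZZ+(R+R')\ZZ)$ in $\mathbb C$.

\emph{At most $C$ words of a class have given digits on $J\cap W$.} The set $J\setminus W$ lies on one side of $j$. If it lies to the right, two such words have values differing by less than one, so they coincide. If it lies to the left, the integer difference of their values is a $\{0,\pm1\}$-combination of positive powers of $R'$. It is therefore bounded, and each value determines the word.

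To each class, with a chosen member $u_0$, attach the function equal to $(-1)^{v(u)-v(u_0)}$ on the class and zero elsewhere. Let $\Pi_j$ be the projection onto the span of these functions, tensored with the identity in the digits outside $J$. If $z_j=-1$, then $\Pi_j\chi^{(k)}=\chi^{(k)}$. Hence Lemma \ref{obst}, with $g_j=\Pi_jf$, gives
\[
\alpha\|f\|^2\le\beta\sum_{j\in W}\|\Pi_jf\|^2
\]
for every $f$ of mean zero which depends only on the digits in $W$.

Let $P_W$ be the projection onto the functions of those digits. Normalize the function attached to a class. By the second count and Cauchy--Schwarz, its average over the digits in $J\setminus W$ has squared norm at most $C2^{-|J\setminus W|}$. By the first count,
\[
\tr(P_W\Pi_j)\le CR^{2n}2^{|W\setminus J|-|J\setminus W|}\le C2^{4n}(R^2/8)^n.
\]
Summing over an orthonormal basis of admissible $f$ gives $\alpha\le C\beta n(R^2/8)^n$. Since $R^2<8$, this fails for large $n$.
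\end{proof}

An example is the real root $R=2.2055\ldots$ of $t^3-2t^2-1$. No power of it is rational or quadratic.

\begin{proof}[Proof of Theorem \textup{\ref{two}(c)}]
By (a), and after excluding (i)--(iii), it remains to treat irrational $R$ with $R^2=sR+d$, where $s\ne0$ is an integer, $d$ is odd and $|d|\ge3$. Replacing $R$ by $-R$ if necessary, assume $s>0$.

In a relation as in (I), the last nonzero coefficient is divisible by $d$. So $\gamma_i=0$ for $i>0$. The coefficient of $R$ in $R^i$ is $u_i$, where $u_0=0$, $u_1=1$ and $u_{i+1}=su_i+du_{i-1}$. The relation therefore gives $\sum_{i\ge1}\gamma_{-i}u_i=0$.

If $d<0$, the roots $\lambda>\lambda'$ are positive and $\lambda>2$, so $u_{i+1}=\lambda u_i+\lambda'^i>2u_i$. If $d>0$ and $s\ge2$, then also $u_{i+1}\ge2u_i$. In both cases $u_n>\sum_{i<n}u_i$ for $n\ge1$. So (I) holds, and Theorem \ref{main} applies.

There remains the case $s=1$, $d\ge3$. Now $u_1=u_2=1$, and by induction $u_n>\sum_{i<n}u_i$ for $n\ge3$. The only nontrivial relations are thus $\pm(R^2-R-d)=0$. Repeat the proof of Theorem \ref{main}(2), with $\varphi$ as in \eqref{phi}, $j\ge3$, and coefficients of $\psi$ tending to $(-1)^\gamma$. Equation \eqref{rel} has additional solutions, in which the digits $j-2,j-1$ are $10$ in one word and $01$ in the other. They carry the extra sign $(-1)^d=-1$. We obtain
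\[
h_jM_j\in\cC,\qquad h_j=(I-X)_{j-2,j-1}\,q_j,
\]
where $X$ interchanges the indicators $1_{01}$ and $1_{10}$ and annihilates $1_{00}$ and $1_{11}$. We have $0\le h_j\le2q_j$. The kernel of $I-X$ is spanned by $\zeta=1_{01}+1_{10}$.

We claim that $q_j\le C(h_j+h_{j-1})$. These operators act on four consecutive digits, so it suffices to show that $h_jf=h_{j-1}f=0$ implies $q_jf=0$ in that finite-dimensional space. Write $r=1_0-1_1$. The first equation gives $q_jf=g\otimes\zeta\otimes r$, with $g$ a function of digit $j-3$. Now $q_j$ commutes with $h_{j-1}$, and $(I\otimes q)\zeta=-\frac12r\otimes r$. So the second equation gives $(I-X)(g\otimes r)=0$. Since $\zeta$ is not a simple tensor, $g=0$. This proves the claim.

For $n\ge2$, put $A_n=\sum_{j>n}h_jM_j$. By \eqref{tele}, $A_n\le3(I-P_n)$, and $A_n\in\cC$. By the claim,
\[
h_jM_j+h_{j-1}M_{j-1}\ge\theta(h_j+h_{j-1})M_j\ge\theta C^{-1}q_jM_j.
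\]
Summing over $j>n+1$ and using \eqref{tele}, we get $2A_n\ge\theta C^{-1}(I-P_{n+1})$. Theorem \ref{crit} completes the proof.
\end{proof}

Theorem \ref{two} leaves undecided only algebraic integers of odd norm and degree at least three. Remark \ref{units} and case (iv) show that both answers occur already among cubic units. We do not know an explicit description of the exceptional scales in this class. Nor do we know whether $\varepsilon=0$ is possible in \eqref{parseval} at a transcendental scale.

\end{document}
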